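\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{knowntheorem}{Theorem}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem*{question}{Question}
\newtheorem*{remark}{Remark}
\newtheorem*{definition}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\err}{\mathcal E}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ex}{ex}

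\title{A local limit theorem for the cokernel of a random $0/1$ matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The cokernel of an $n\times n$ matrix of independent fair bits is typically a finite abelian group of order $n^{(1/2+o(1))n}$. We show that, once the length and the first $O(\log^2n)$ digits of this order are given, the whole group follows the Cohen--Lenstra measure. The error, in total variation, is smaller than any power of $n$. As a consequence, the absolute value of the determinant is prime with probability asymptotic to $0.8715\ldots/(n\log n)$, and its largest prime factor obeys Dickman's law. The proof follows the entropy of the process of corners of the matrix, and rests on the reversibility of that process.
\end{abstract}

\section{Introduction}

This paper is about the arithmetic of a matrix of zeros and ones, at all primes simultaneously. A non-singular integer matrix $M$ of size $n$ determines a finite abelian group
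\[
\coker(M)=\Z^n/M\Z^n,\qquad \#\coker(M)=|\det M|.
\]
Let $M_n$ have independent entries, each uniform on $\{0,1\}$.

\begin{question}
Which groups occur as $\coker(M_n)$, and how often? What kind of integer is $\det M_n$?
\end{question}

For finitely many primes, the answer is given by the weights of Cohen and Lenstra \cite{CL}. Friedman and Washington \cite{FW} proved this for Haar random $p$-adic matrices, and Wood showed that the law of the entries does not matter.

\begin{knowntheorem}[{\cite[Corollary 3.4]{Wo}}]
Let $P$ be a finite set of primes and $G$ a finite abelian group whose order has all its prime factors in $P$. The probability that the $P$-part of $\coker(M_n)$ is isomorphic to $G$ tends to
\[
\frac1{\#\Aut G}\prod_{p\in P}\prod_{i\ge1}(1-p^{-i}).
\]
\end{knowntheorem}

This describes a bounded piece of a group whose order is about $n^{n/2}$. Most of that order is expected to come from exponentially large primes. Nguyen and Wood \cite{NW} controlled the rank modulo such primes, and so found the probability that the cokernel is cyclic. Their work leaves open which large primes divide the determinant.

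\subsection{The present paper}

\paragraph{The process of corners.}
Lvov \cite{Lv1,Lv2} studies the cokernels of the top-left corners of a Haar random $p$-adic matrix as a Markov chain. In \cite{Lv1} he does this for symmetric matrices. There a step of the chain is encoded by a group $H$ of rank one with two elements $v_1,v_2$. It goes from $H/v_1$ to $H/v_2$, and exchanging the two elements proves reversibility.

The Markov property depends on each new column being uniform in the current cokernel. A column of bits has only $2^n$ values, so given the matrix it is very far from uniform. We show that it is nevertheless almost uniform for an observer who knows the cokernel only as an abstract group. The exchange of $v_1$ and $v_2$, which makes sense over $\Z$ and without symmetry, is the main tool.

\paragraph{Main results.}
Put $\omega=1/\lceil n^{\log n}\rceil$. Divide the positive integers into blocks according to the value of $\lfloor\omega^{-1}\log d\rfloor$. For a block $I$, let $\mu_I$ be the probability measure on abelian groups with order in $I$ that is proportional to $1/\#\Aut G$.

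\begin{theorem}\label{thm:main}
For every $A>0$,
\[
\sum_I\ \sum_{G:\ \#G\in I}\Big|\PP\big(\coker(M_n)\cong G\big)-\PP\big(|\det M_n|\in I\big)\,\mu_I(G)\Big|=O_A(n^{-A}).
\]
\end{theorem}

For the determinant, this is a local limit theorem with singular series
\[
\mathfrak S(d)=\frac1{c_0}\prod_{p^k\|d}\ \prod_{i=1}^k(1-p^{-i})^{-1},\qquad c_0=\prod_{j\ge2}\zeta(j)=2.2948\ldots
\]

\begin{corollary}\label{cor:llt}
For every $A>0$,
\[
\sum_I\sum_{d\in I}\Big|\PP\big(|\det M_n|=d\big)-\mathfrak S(d)\frac{\PP(|\det M_n|\in I)}{\#I}\Big|=O_A(n^{-A}).
\]
\end{corollary}

The error is small enough to detect primes.

\begin{corollary}\label{cor:primes}
As $n\to\infty$:
\begin{itemize}
\item[(A)] $\displaystyle\PP\big(|\det M_n|\text{ is prime}\big)\sim\frac{2}{c_0\,n\log n}$.
\item[(B)] For fixed $u\ge1$, the probability that $\det M_n$ has no prime factor above $|\det M_n|^{1/u}$ tends to the value of Dickman's function at $u$.
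\item[(C)] The number of prime factors of $\det M_n$, with multiplicity, is even with probability $\frac12+O_A(n^{-A})$.
\end{itemize}
\end{corollary}

\begin{remark}
For a uniform $\pm1$ matrix of size $n+1$, the absolute value of the determinant has the law of $2^n|\det M_n|$, so the corollaries cover that model too. We do not treat other entry laws or symmetric matrices. Nor do we determine the law of the block $I$; its coarse behaviour is given by the central limit theorem for $\log|\det|$ \cite{NV}.
\end{remark}

\subsubsection{Other work}
Rates of convergence for a fixed finite local ring are given in \cite{Lv3}, and \cite{Lv2} studies corners with non-uniform entries over such a ring. We know of no earlier theorem that gives the law of the whole cokernel, or any part of Corollary~\ref{cor:primes}, for a square matrix with independent bounded entries.

Several of our tools are borrowed. The sumset inequalities of \S\ref{sec:sumset} are variants of those of Ruzsa \cite{Ru} and Kaimanovich--Vershik \cite{KV}. That a large dilation costs only a logarithmic factor is an idea of Bukh \cite{Bu}; see \cite{GGMT} for its entropy form. The telescoping in \S\ref{sec:deduction} is in the spirit of Tao's entropy decrement argument \cite{Ta}. The count of vectors in \S\ref{sec:LO} follows the container approach of \cite{CMMM}, and the restriction to primes dividing a minor comes from \cite{NW}.

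\section{Outline of the proof of Theorem~\ref{thm:main}}

We attach to the cokernel the classes of some random vectors, and measure how much entropy they lack. Reversibility shows that the missing entropy falls at each step, unless a random column lacks as much as each of its two parts. In that case addition does not increase entropy, and sumset inequalities force the column to be uniform. Uniform columns and rows then produce the Cohen--Lenstra measure. This section states three inequalities that express these steps, and deduces the theorem from them.

\subsection{Notation}

Put $L=\log n$ and $\Xi=\exp(n^{1/50})$. A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$. The signs $\approx$ and $\lesssim$ denote equality and inequality up to a negligible additive error. A \emph{scale} is a number $\omega^j$, where $j$ is an integer and $1\le j\le L^{O(1)}$. An \emph{$\varepsilon$-cube} is a cell of the grid of mesh $\varepsilon$. All exponents $O(1)$ are fixed as $n\to\infty$.

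Let $M$ be an infinite matrix of independent fair bits, $M_m$ its top-left $m\times m$ corner, and $G_m=\coker(M_m)$. If $M_m$ is singular, we replace both $G_m$ and $M_m^{-1}$ by $0$. We write $G^\vee=\mathrm{Hom}(G,\Q/\Z)$. The rank of a finite group $G$ is its least number of generators, and $\ex G$ is its exponent.

Entropy and mutual information are denoted by $\HH$ and $\II$. Conditional relative entropies are always averaged over the conditioning. We use the variational inequality
\begin{equation}\label{eq:DV}
\E_P\log(P/P')\ \ge\ \E_P\log F-\log\E_{P'}F\qquad(F\ge0).
\end{equation}
All our discrete variables take $\exp(n^{O(1)})$ values. So changing them on an event of negligible probability changes entropies negligibly, and we discard such events freely.

\paragraph{Cohen--Lenstra weights.}
By \cite{CL}, $\sum_T(\#T)^{-z}/\#\Aut T=\prod_{j\ge1}\zeta(z+j)$ for $z>0$, the sum being over finite abelian groups. Hence
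\[
\mu_1(T)=\frac1{c_0\,\#T\,\#\Aut T}
\]
is a probability measure. Also $\mu_1(\#T>X)=O(X^{-1/2})$ and $\sum_{\#T\le X}1/\#\Aut T=O(\log X)$.

There are $\#G$ classes of extensions $0\to\Z\to H\to G\to0$, and they have no non-trivial automorphisms. Sort them by $H\cong\Z\oplus T$, which has $2\,\#T\,\#\Aut T$ automorphisms. This gives
\begin{equation}\label{eq:ext}
\frac{\#G}{\#\Aut G}=\sum_T\frac{\#\{(a,\tau)\in\Z_{>0}\times T:\ (\Z\oplus T)/(a,\tau)\cong G\}}{\#T\,\#\Aut T}.
\end{equation}
The sum of \eqref{eq:ext} over the orders in an interval of length $Y$ inside $[1,X]$ is $c_0Y+O(X^{1/2})$. So if $\Lambda\subset[\frac12\log\Xi,\infty)$ is an interval whose length $\lambda$ is a scale, then
\begin{equation}\label{eq:mass}
\frac1{c_0\lambda}\sum_{\log\#G\in\Lambda}\frac1{\#\Aut G}\approx1.
\end{equation}

\subsection{The marked group associated with a corner}

\begin{definition}
A \emph{marked group} $\Sigma$ consists of a finite abelian group $G$, \emph{column marks} $g_1,\dots,g_k\in G$, \emph{row marks} $h_1,\dots,h_l\in G^\vee$, and rational \emph{pairings} $B_{ij}\equiv h_i(g_j)\bmod\Z$. Its \emph{position} is $(\log\#G,B)\in\R^{1+kl}$.
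\end{definition}

Vectors $g_j,h_i\in\Z^m$ define a marking of $G_m$, with $B_{ij}=h_i^TM_m^{-1}g_j$.

Colour each index in $\{1,\dots,m\}$ red or blue. The \emph{state} $s$ is the pair consisting of the numbers of red and of blue indices; the laws below depend on the colouring only through $s$. All our states are within $L^{O(1)}$ of
\[
s_*=\big(n-\lfloor n^{19/20}\rfloor,\ \lfloor n^{19/20}\rfloor\big).
\]
We write $s+c$ for the state obtained by giving the colour $c$ to the index $m+1$.

Fix $N=n+L^{O(1)}$, larger than every $m$ considered. For $m<j\le N$, write the first $m$ entries of column $j$ as the sum of a vector supported on the red indices and one supported on the blue indices. Do the same for row $j$. These vectors form the \emph{pool} of column and row marks. They are independent of each other and of $M_m$. We define:
\begin{itemize}
\item $C_r$, the group $G_m$ marked by both parts of $r$ columns and of $r$ rows of the pool;
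\item $\Omega_s$, the $\varepsilon_m$-cube containing the matrix of pairings of the whole pool, where $\varepsilon_m=\omega^{2(N-m)}$;
\item $x$ and $y$, the first $m$ entries of column $m+1$ and of row $m+1$;
\item $E$, the entries in places $m+1,\dots,N$ of that column and that row.
\end{itemize}
By transposition, every statement about columns has a counterpart for rows.

\subsection{The relation between $G_m$ and $G_{m+1}$}\label{sec:pivot}

Suppose that $\Sigma$ has distinguished marks $g_0,h_0$ with $q=B_{00}\ne0$. Put
\[
H=\{(\gamma,z)\in G\times\Q:\ z\equiv h_0(\gamma)\},\qquad \phi(\gamma,z)=z,\qquad v_1=(0,1),\qquad v_2=(g_0,q).
\]
Then $G=H/v_1$. The \emph{pivot} $\Sigma'$ is the group $G'=H/v_2$, of order $|q|\,\#G$. Its column marks are $v_1$ and the $(g_j,B_{0j})$, and its row marks are $\phi/q$ and the $h_i-B_{i0}\phi/q$. Its pairings are
\begin{equation}\label{eq:pivot}
B'_{00}=\frac1q,\qquad B'_{0j}=\frac{B_{0j}}q,\qquad B'_{i0}=-\frac{B_{i0}}q,\qquad B'_{ij}=B_{ij}-\frac{B_{i0}B_{0j}}q .
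\end{equation}
The map $w\mapsto(w\bmod v_2,\ \phi(w)/q)$ identifies $H$ with the corresponding group for $\Sigma'$, with $v_1$ and $v_2$ exchanged. So pivoting is a functorial involution, and $\Aut\Sigma'\cong\Aut\Sigma$. This is the analogue of the involution in \cite[\S3]{Lv1}.

Now let $g_j,h_i\in\Z^{m+1}$ have truncations $\bar g_j,\bar h_i\in\Z^m$. Mark $G_m$ by these truncations and by $g_0=x$, $h_0=-y$, with the pairings involving $g_0,h_0$ shifted by integers as follows:
\[
q=M_{m+1,m+1}-y^TM_m^{-1}x,\qquad B_{0j}=g_{j,m+1}-y^TM_m^{-1}\bar g_j,\qquad B_{i0}=\bar h_i^TM_m^{-1}x-h_{i,m+1}.
\]
The map $u\mapsto(\bar u,\ u_{m+1}-y^TM_m^{-1}\bar u)$ identifies $H$ with the quotient of $\Z^{m+1}$ by the first $m$ columns of $M_{m+1}$. It sends the last coordinate vector to $v_1$ and the last column to $v_2$. Moreover, \eqref{eq:pivot} is the block formula for $M_{m+1}^{-1}$. So \emph{the pivot is $G_{m+1}$, marked by the $g_j$, the $h_i$, and the last coordinate vector}. We denote this vector by $e$ as a column mark and by $e^\vee$ as a row mark.

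\subsection{Deficiency}

Fix a representative of each isomorphism class of finite abelian groups. Identify $G_m$ with its representative by a uniformly random isomorphism. Marks then become random elements of a fixed group or its dual.

\begin{definition}
Let $\Sigma$ be a marking of $G=G_m$ with $k$ column marks and $l$ row marks. Let $S$ be a random variable (side information), and $\varepsilon$ a scale. If $Q$ is the $\varepsilon$-cube containing the position of $\Sigma$, put
\[
D_\varepsilon(\Sigma\mid S)=\log(c_0\varepsilon^{1+kl})+\E\log\big((\#G)^{k+l}\#\Aut G\big)-\HH(\Sigma\mid S,Q).
\]
If $g$ is a further column mark and $Q_g$ is the $\varepsilon$-cube containing its $l$ pairings, put
\[
\delta_\varepsilon(g\mid\Sigma,S)=\E\log\#G+l\log\varepsilon-\HH(g\mid\Sigma,S,Q_g).
\]
\end{definition}

These quantities measure the entropy that is missing inside a cube. By \eqref{eq:mass}, $D_\omega(G_n)$ is, up to a negligible error, the relative entropy of $G_n$ given its block $I$ with respect to $\mu_I$. (Lemma~\ref{lem:LO} will show that $\#G_n\ge\Xi$ outside a negligible event.) By Pinsker's inequality, it is enough to show that $D_\omega(G_n)$ is negligible.

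Let $g_{\rm red},g_{\rm blue}$ be column marks of the pool outside $C_r$. At any scale $\varepsilon\le\omega\varepsilon_m$, define
\begin{gather*}
\Phi(s,r)=D(C_r\mid\Omega_s),\qquad \beta(s,r)=\delta(g_{\rm red}+g_{\rm blue}\mid C_r,\Omega_s),\\
\alpha_c(s,r)=\delta(g_c\mid C_r,\Omega_s),\qquad \alpha=\alpha_{\rm red}+\alpha_{\rm blue}.
\end{gather*}

\subsection{Three inequalities}

We prove the following statement for larger and larger $A$.
\begin{quote}
$(\mathrm I_A)$\quad For every $R=L^{O(1)}$ there is a scale $\varepsilon$ such that $D_\varepsilon(C_r)\le O(n^{-A})$ for all $r\le R$ and all states within $R$ of $s_*$.
\end{quote}
It is trivial for $A=-4$. From now on we assume $(\mathrm I_A)$, and write $\err$ for any bound of the form $L^{O(1)}n^{-A-1/50}$. The next four statements hold whenever the pool contains the marks they refer to.

\begin{lemma}\label{lem:basic}
Up to negligible errors, $\Phi,\alpha_c,\beta$ are non-negative and independent of the scale. Moreover,
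\[
\beta(s,r)\le\alpha(s,r+1)+\err,\qquad \Phi(s,r+1)\le\Phi(s,r)+2\alpha(s,r+1)+\err .
\]
\end{lemma}

\begin{proposition}[Reversibility]\label{prop:rev}
For each colour $c$,
\[
\Phi(s+c,r+1)+2\alpha_c(s+c,r)\le\Phi(s,r+1)+2\beta(s,r+2)+\err .
\]
\end{proposition}

\begin{proposition}[Sums]\label{prop:sum}
There are an absolute constant $C$ and an integer $J\le CL$ such that
\[
\alpha(s,r)\le CL\big(2\alpha(s,r+J)-\alpha(s,r)-2\beta(s,r)\big)+\err .
\]
\end{proposition}

\begin{proposition}[Mixing]\label{prop:mix}
Let $t=2\lceil L^4\rceil+1$, and let the states $s_0,\dots,s_t=s$ be obtained by adding red indices one at a time. Then both $\Phi(s,0)$ and $D_\omega(G_m)$ are at most
\[
CL^9\sum_{j<t}\beta(s_j,1)+\err,
\]
where $C$ is absolute.
\end{proposition}

Their proofs occupy \S\S\ref{sec:claims}--\ref{sec:mix}.

\subsection{Deduction of Theorem~\ref{thm:main}}\label{sec:deduction}

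Let $L^3\le R\le L^{O(1)}$, and put $\Theta=L^{15}R$ and $N=n+\lceil3\Theta L^2\rceil$. Write $\av f$ for the average of $f(s,r)$ over $|s-s_*|_1\le\Theta L^2$ and $0\le r\le RL^2$, with weights proportional to
\[
\exp\big(-|s-s_*|_1/\Theta-r/R\big).
\]
The weights are negligible where we have truncated. So, for the functions above and up to negligible errors, shifting $s$ by $j$ steps multiplies the average by $1+O(j/\Theta)$. Increasing $r$ by $j$ multiplies it by at most $1+O(j/R)$.

By Lemma~\ref{lem:basic}, $\av\beta\le2\av\alpha+\err$. Average Proposition~\ref{prop:rev} and add the two colours:
\[
\av\alpha-2\av\beta\le O\big(\av\Phi/\Theta+\av\alpha/R\big)+\err .
\]
Inserting this in the average of Proposition~\ref{prop:sum} gives
\begin{equation}\label{eq:loop}
\av\alpha\le O\big(L\av\Phi/\Theta+L^2\av\alpha/R\big)+\err .
\end{equation}
The level $r=1$ has weight of order $1/R$. So Proposition~\ref{prop:mix} and Lemma~\ref{lem:basic} give
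\[
\av\Phi\le\av{\Phi(\cdot,0)}+O(R\av\alpha)+\err\le O(L^{13}R\av\alpha)+\err .
\]
Now \eqref{eq:loop} reads $\av\alpha\le O(\av\alpha/L)+\err$. Hence $\av\alpha$, $\av\beta$ and $\av\Phi$ are all at most $\err$.

Each point with $|s-s_*|_1\le\Theta$ and $r\le R$ has weight $L^{-O(1)}$, so $\Phi,\beta\le\err$ at all such points. Since $D(C_r)\le\Phi(s,r)$, we have proved $(\mathrm I_{A+1/100})$. Therefore $(\mathrm I_A)$ holds for every $A$. Proposition~\ref{prop:mix} at $s_*$ then gives $D_\omega(G_n)\le O(n^{-A})$ for every $A$. \qed

\subsection{Deduction of the corollaries}

Outside a negligible event,
\begin{equation}\label{eq:size}
\log|\det M_n|=\tfrac12n\log n+O(n).
\end{equation}
The upper bound is Hadamard's inequality. For the lower bound, write $|\det M_n|$ as the product of the distances from each column to the span of the earlier ones. A random sign vector is at distance at least $\sqrt j/2$ from a fixed subspace of codimension $j$, except with probability $O(e^{-cj})$ \cite{TV1}. Adding the all-ones vector to the span, we can apply this to all but the last $\sqrt n$ columns. The remaining distances are at least $\exp(-L^{3/2})$, by Lemma~\ref{lem:LO}(a).

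Corollary~\ref{cor:llt} follows from Theorem~\ref{thm:main}, \eqref{eq:mass}, and the formula $\sum_{\#G=d}1/\#\Aut G=c_0\mathfrak S(d)/d$ of \cite{CL}.

By Theorem~\ref{thm:main} and \eqref{eq:ext}, we can generate $|\det M_n|$ from its block $I$ as follows, up to a negligible error. Choose $T$ with law $\mu_1$, choose $a$ uniformly among the integers with $a\,\#T\in I$, and take $a\,\#T$. Thus $a$ is uniform in an interval $[X,e^\omega X)$, and $\omega$ is much larger than $\exp(-c\sqrt{\log X})$. The prime number theorem with its classical error term applies to such intervals, both for primes and for the Liouville function. With $\mu_1(0)=1/c_0$ and \eqref{eq:size}, this gives (A) and (C). Part (B) follows because Dickman's law holds in these intervals \cite[Theorem 3]{Hi}. \qed

\section{Proofs of the basic claims}\label{sec:claims}

\subsection{Linear forms in a column}\label{sec:LO}

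Let $W$ be the $m\times l$ matrix whose columns are the row marks of the pool. For $\xi\in\R^l$ put $v_\xi=(M_m^T)^{-1}W\xi$. Each $\theta\in G_m^\vee$ has the form $g\mapsto v_\theta\cdot g$, where $M_m^Tv_\theta\in\Z^m$. Write $|\cdot|$ for the supremum norm and $\|\cdot\|$ for the distance to $\Z$. For a colour $c$, let $d_c(v)^2$ be the sum of $\|v_i\|^2$ over the indices of that colour. A column mark $g$ of colour $c$ satisfies
\begin{equation}\label{eq:cos}
|\E\,e^{2\pi i\,v\cdot g}|\le\exp(-2d_c(v)^2).
\end{equation}
Put $\rho=\lceil L^2\rceil$ and $a_*=\lceil9\log_2n\rceil$.

\begin{lemma}\label{lem:LO}
Outside a negligible event, the following hold.
\begin{itemize}
\item[(a)] $M_m$ is invertible, its inverse has operator norm at most $\exp(L^{3/2})$, and $G_m$ has rank at most $\rho$.
\item[(b)] The row marks satisfy no non-trivial relation in $G_m^\vee$ with coefficients bounded by $\Xi$.
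\item[(c)] If $n^9<|\xi|\le\Xi$, then $d_c(v_\xi)^2\ge n^{1/25}$ for both colours.
\item[(d)] Let $K\le\Xi/3$ be a positive integer. If $\theta$ is not an integer combination of row marks with coefficients bounded by $K$, there is an integer $0\le a\le a_*$ such that $d_{\rm red}(2^av_\theta+v_\xi)^2\ge n^{1/25}/10$ whenever $|\xi|\le K$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of (a)]
By \cite[Theorem 2.1]{TV2}, for every $A$ there is $A'$ such that the least singular value of $M_m$ is below $n^{-A'}$ with probability $O(n^{-A})$. This gives the norm bound.

Suppose that the corank modulo some prime $p$ exceeds $\rho$. Then we can delete $\rho$ rows and $\rho$ columns without changing the rank modulo $p$. The remaining minor is divisible by $p$, and the deleted $\rho\times\rho$ block is determined modulo $p$ by the other entries. The minor vanishes with probability $O(e^{-cn})$ \cite{KKS}, and otherwise has at most $n^2$ prime factors. So the probability is $O\big(m^{2\rho}(e^{-cn}+n^22^{-\rho^2})\big)$.
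\end{proof}

The other parts rest on two claims, each valid outside a negligible event.

\begin{claim}\label{cl:sparse}
For every $|\xi|\le\Xi$, either $d_c(v_\xi)^2\ge n^{1/25}$ for both colours, or $v_\xi$ is within Euclidean distance $n^{1/20}$ of an integer vector with at most $n^{1/3}$ non-zero coordinates.
\end{claim}

\begin{proof}
The law of $(M_m,W)$ is invariant under permuting the rows of $M_m$. So the blue coordinates of the vectors $v_\xi$ may be regarded as a uniformly random subset of the given size. Apply Chernoff's bound for sampling without replacement to each $\xi$ in a grid of mesh $1/\Xi$. There are $\Xi^{O(l)}$ grid points, and the failure probability is $\exp(-cn^{1/20})$ for each. We obtain the first alternative whenever $v_\xi$ is at distance more than $n^{1/20}$ from $\Z^m$.

Suppose instead that $v_\xi$ is within $n^{1/20}$ of $u\in\Z^m$. Then $|u|\le\Xi^2$ and $M_m^Tu=W\xi+M_m^T(u-v_\xi)$. The matrix $M_m-\E M_m$ has norm $O(\sqrt n)$, except with exponentially small probability. So $M_m^Tu$ is within $O(n^{11/20})$ of $W\xi'+z(1,\dots,1)$, for an integer vector $|\xi'|\le\Xi$ and an integer $|z|\le n$. It therefore lies in a set, depending only on $W$, of at most $e^{o(n)}(Cn^{1/20})^m$ integer vectors. Let $p(u)$ be the largest atom of the product of $u$ with a column of fair bits. It suffices to show that
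\begin{equation}\label{eq:count}
\sum_up(u)^m\le e^{o(n)}(Cn^{-1/10})^m,
\end{equation}
where $u$ ranges over the integer vectors with $|u|\le\Xi^2$ and more than $n^{1/3}$ non-zero coordinates.

For a set $Y$ of indices, put
\[
F(z)=\exp\Big(-2\sum_{j\in Y}\|zu_j\|^2\Big),\qquad p_Y=\int_0^1F,\qquad \|b\|_F^2=\frac1{p_Y}\int_0^1\|zb\|^2F(z)\,dz\quad(b\in\Z).
\]
Then $p(u)\le p_Y$ by Fourier inversion, and $p_Y\ge\Xi^{-3}$. Start with $Y$ empty, and add indices as long as some index multiplies $p_Y$ by at most $1-n^{-1/5}$. This stops with $\#Y\le n^{1/3}$. Every remaining coordinate of $u$ then belongs to $V=\{b:\|b\|_F\le n^{-1/10}\}$. One of these coordinates is non-zero, so $\#V\ge2$.

Let $j=\lfloor n^{1/10}/10\rfloor$. The $j$-fold sumset of $V$ has at least $j\,\#V/2$ elements. Each of them has $\|b\|_F\le1/10$, and so $|\widehat F(b)|\ge p_Y/2$. Since $\sum_b|\widehat F(b)|^2\le p_Y$, we get $\#V\le8/(jp_Y)$. There are $e^{o(n)}$ choices for $Y$ and the coordinates in $Y$. Each contributes at most $(\#V)^{m-\#Y}p_Y^m\le(8/j)^{m-\#Y}$ to \eqref{eq:count}.
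\end{proof}

\begin{claim}\label{cl:rigid}
Let $u\in\R^m$ and $\xi\in\R^l$. Suppose that all but at most $n^{0.96}$ coordinates of $u$, and all coordinates of $M_m^Tu-W\xi$, are within $n^{-9}$ of $\Z$. Then all coordinates of $u$ and $\xi$ are within $n^{-2}$ of $\Z$.
\end{claim}

\begin{proof}
Work modulo $1$. Round $\xi$ and the exceptional coordinates of $u$ to multiples of $n^{-9}$, and the other coordinates to $0$. There are $e^{o(n)}$ rounded pairs, and the $m$ conditions on $M_m^Tu-W\xi$ persist with tolerance $n^{-7}$. If some $\|u_i\|\ge n^{-6}$, revealing row $i$ last shows that they hold with probability at most $2^{-m}$. So we can assume that all $\|u_i\|<n^{-6}$.

Then $W\xi$ is within $n^{-4}$ of $\Z^m$. There are only $\exp(L^{O(1)})$ rounded vectors $\xi$. If some $\|\xi_j\|\ge n^{-3}$, revealing the $j$th mark last bounds the probability by $2^{-n^{0.9}}$.
\end{proof}

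\begin{proof}[Proof of (b), (c) and (d)]
A relation as in (b) means that $v_\xi\in\Z^m$. By Claim~\ref{cl:sparse}, $v_\xi$ has $O(n^{1/3})$ non-zero coordinates. Claim~\ref{cl:rigid} then applies to $(zv_\xi,z\xi)$ for all real $z$, and forces $\xi=0$.

For (c), suppose that the second alternative of Claim~\ref{cl:sparse} holds, with integer vector $u$. Then $|M_m^Tu-W\xi|\le n^2$, so Claim~\ref{cl:rigid} applies to $(zu,z\xi)$ for $0\le z\le n^{-11}$. By continuity, $n^{-11}|\xi|\le n^{-2}$.

For (d), suppose that the inequality fails for each $a$, at some $\xi_a$. Put $\zeta_a=\xi_{a+1}-2\xi_a$. Then $d_{\rm red}(v_{\zeta_a})^2<n^{1/25}$. By Claim~\ref{cl:sparse}, all but $O(n^{1/3})$ coordinates of $v_{\zeta_a}$ have absolute value at most $1/10$. Set $\xi=2^{-a_*}\xi_{a_*}$ and $u=v_\theta+v_\xi$, so that
\[
2^au=(2^av_\theta+v_{\xi_a})+\sum_{a\le b<a_*}2^{a-b-1}v_{\zeta_b}.
\]
For all but $O(Ln^{1/3})$ red indices $i$, it follows that $\|2^au_i\|\le1/5$ for every $a\le a_*$, and hence $\|u_i\|\le2^{-a_*}\le n^{-9}$. Also $M_m^Tu-W\xi$ is integral. By Claim~\ref{cl:rigid}, $u$ and $\xi$ are within $n^{-2}$ of integer vectors $u'$ and $\xi'$. The integer vector
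\[
M_m^T(v_\theta-u')+W\xi'=M_m^T(u-u')-W(\xi-\xi')
\]
has norm less than $1$, so it vanishes. Thus $\theta=-\sum_i\xi'_ih_i$ with $|\xi'|\le K$.
\end{proof}

\subsection{The pairings are flat at small scales}

Let $g$ be a column mark, or the sum of a red and a blue one. Write $\pi(g)=W^TM_m^{-1}g\in\R^l$ for its pairings with the row marks of the pool.

\begin{lemma}\label{lem:flat}
Condition on $M_m$, the row marks, and the column marks not involved in $g$. Divide $\R^l$ into boxes, by cutting each axis into intervals with lengths between some scale and $\omega^{1/2}$. Then $\pi(g)$ can be coupled with a vector that is uniform given its box, so that the two are within $\Xi^{-1/2}$ outside a negligible event. This remains true if two row marks $h,h'$ are replaced by $h+h',h'$.
\end{lemma}

\begin{proof}
Let $\eta\in\R^l$ have independent coordinates with a fixed law, of finite variance and with Fourier transform supported in $[-1,1]$. Let $f$ be the density of $\pi(g)+n\eta/\Xi$. By \eqref{eq:cos} and Lemma~\ref{lem:LO}(c), $|\widehat f(\xi)|\le\exp(-2n^{1/25})$ for $|\xi|\ge n^{10}$, and $\widehat f$ vanishes for $|\xi|>\Xi/n$.

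Fix a Schwartz function $\psi$ with $\widehat\psi=1$ on $[-1,1]$. Let $f_i$ be the convolution of $f$ with $n^{10}\psi(n^{10}\,\cdot)$ in the $i$th coordinate. Then $|f-f_i|\le O(\Xi^l\exp(-2n^{1/25}))$ everywhere, and both functions have negligible mass outside $[-\Xi,\Xi]^l$. So $\|f-f_i\|_1$ is negligible. Also $\|\partial_if_i\|_1=O(n^{10})$. Hence averaging $f$ over the intervals of the $i$th axis changes it negligibly in $L^1$. Do this for each axis in turn.
\end{proof}

The distance $\Xi^{-1/2}$ is negligible relative to every scale. So whenever only cubes are concerned, we may treat $\pi(g)$ as uniform in its box. We record two consequences for the step from $s$ to $s+c$. By Lemma~\ref{lem:LO}(a), the map of positions given by \eqref{eq:pivot}, and its inverse, have first and second derivatives of size $\exp(O(L^{3/2}))$.

\begin{itemize}
\item[(F1)] Let $\Lambda$ be the $\lambda$-interval containing $\log\#G_{m+1}$. Let either $\lambda=\omega$ and $S=\Lambda$, or $\lambda=\omega\varepsilon_{m+1}$ and $S=(\Lambda,\Omega_{s+c})$. Given $G_m$, $y$, $S$ and the sign of $q$, we may treat $q$ as uniform in the interval that $\Lambda$ allows.
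\item[(F2)] Outside a negligible event, $(\Omega_s,E)$ determines $\Omega_{s+c}$, and $(G_m,\Omega_s,E)$ determines $\Lambda$.
\end{itemize}

To see this, note first that the pairings at $s+c$ are within $\omega^{1/2}\varepsilon_{m+1}$ of the boundary of their cube with negligible probability, by Lemma~\ref{lem:flat}. This gives the first half of (F2). For (F1), apply the lemma to $x$, with $y^TM_m^{-1}x$ as one coordinate, and condition also on $E$. Cut that axis according to $\Lambda$ and the sign of $q$, and cut the other axes at scale $\varepsilon_m$. The box and the conditioning then determine $S$ outside a negligible event, which proves (F1). By (F1), $\log\#G_{m+1}$ is within $\omega^{1/2}\lambda$ of an end of $\Lambda$ with negligible probability. This gives the rest of (F2).

\subsection{Rules for the deficiency}

\paragraph{(R1)} More side information can only increase $D$ and $\delta$. Adding column marks to $\Sigma$ can only increase $\delta(g\mid\Sigma,S)$, for a column mark $g$. The chain rule for entropy gives
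\begin{equation}\label{eq:chain}
D(\Sigma,g\mid S)=D(\Sigma\mid S)+\delta(g\mid\Sigma,S)+\II(\Sigma;Q_g\mid S,Q).
\end{equation}

\paragraph{(R2)} Passing from the scale $\varepsilon$ to $\omega\varepsilon$ increases $\delta$ at most negligibly. This remains so if we also replace $g$ by $\pm g+g'$, where the sign and the mark $g'$ are known from the conditioning, or replace row marks $h,h'$ by $h+h',h'$. Indeed, the image of an $\varepsilon$-cube under these maps meets at most $\omega^{-l}$ of the smaller cubes, up to a negligible relative error.

\paragraph{(R3)} Suppose that the row marks of $\Sigma$ are pool marks, or sums of disjoint pairs of them. By Lemma~\ref{lem:LO}(b) and the Erd\H os--Tur\'an--Koksma inequality, the number of $g\in G$ compatible with a given $\varepsilon$-cube is $\varepsilon^l\#G$, up to a negligible relative error. So $\delta(g\mid\Sigma,S)$ is, up to a negligible error, the relative entropy with respect to the uniform measure on those elements. In the same way, $D$ is the relative entropy with respect to the weights
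\[
1\big/\big(c_0\varepsilon^{1+kl}(\#G)^{k+l}\#\Aut G\big).
\]
By \eqref{eq:mass}, these have total mass $\lesssim1$ on the marked groups in a cube that satisfy Lemma~\ref{lem:LO}(b). In particular $\delta\gtrsim0$ and $D\gtrsim0$.

\paragraph{(R4)} Suppose that all the marks are pool marks, or sums of disjoint red and blue pairs, that $S=\Omega_s$, and that $\varepsilon\le\omega\varepsilon_m$. By Lemma~\ref{lem:flat}, given $\Sigma$ and $\Omega_s$, the pairings of $g$ are a fixed linear image of a uniform point of a cube specified by $\Omega_s$. So the last term of \eqref{eq:chain} is negligible. Also, a cube of any finer scale is almost uniformly distributed in $Q_g$, so $\delta$ does not depend on $\varepsilon$, up to a negligible error. The same holds for $D(G_m\mid\Omega_s)$ by (F1), and then for $D(\Sigma\mid\Omega_s)$ by \eqref{eq:chain}.

\medskip
It remains to compare deficiencies when a mark of the opposite kind is added. This is the only place where $(\mathrm I_A)$ is used. Call a marked group \emph{derived} if it is obtained from a pool by unimodular changes of the column marks and of the row marks with coefficients $\exp(L^{O(1)})$, by forgetting marks, and by at most one step of \S\ref{sec:pivot}.

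\begin{lemma}\label{lem:cross}
Let $(\Sigma,g,h)$ be derived, where $g$ is a column mark and $h$ a row mark. Suppose that $S$ takes $\exp(L^{O(1)})$ values outside a negligible event. Then, at every scale,
\[
\delta(g\mid\Sigma,S)\le\delta(g\mid\Sigma,h,S)+\err .
\]
\end{lemma}

\begin{proof}
We need only consider marked groups with $\Xi\le\#G\le n^n$ and pairings of size $\exp(L^{O(1)})$. Call a set of their isomorphism classes \emph{thin} if the sum of $1/((\#G)^{k+l}\#\Aut\Sigma)$ over it is at most $\Xi^{-1/4}\exp(L^{O(1)})$. Apply \eqref{eq:DV} with $F=\Xi^{1/8}$ on the set and $F=1$ elsewhere. By (R3) and $(\mathrm I_A)$, the pool lies in a given thin set with probability at most $\err$. Preimages of thin sets under the three operations are thin; for the pivot, we fix $E$ and use $\Aut\Sigma'\cong\Aut\Sigma$. So the same bound holds for derived marked groups.

Let $S'$ consist of $\Sigma$, $S$, $Q_g$ and the $\varepsilon$-interval containing the pairing of $h$ with $g$. By the definitions,
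\[
\delta(g\mid\Sigma,h,S)-\delta(g\mid\Sigma,S)\ge\II(g;h\mid S')-\log(1/\varepsilon).
\]
Call a value of $g$ or $h$ \emph{heavy} if its probability given $S'$ exceeds $(\#G)^{-2/3}$. Given $\Sigma$, there are $\exp(L^{O(1)})$ possibilities for $S'$. So all heavy values lie in a set of size at most $(\#G)^{3/4}$ determined by $\Sigma$. Belonging to such a set is a thin condition. Hence $g$ or $h$ is heavy with probability at most $\err$.

Now take $g$ and $h$ independent given $S'$. The parts of their laws that are not heavy have $\ell^2$ norm at most $(\#G)^{-1/3}$. For $j\ge1$, the matrix $(e^{2\pi i\,jh(g)})_{h,g}$ has operator norm at most $(j^\rho\#G)^{1/2}$. So these parts contribute at most $j^{\rho/2}\Xi^{-1/6}$ to the $j$th Fourier coefficient of $h(g)$. By the Erd\H os--Tur\'an inequality, the probability that neither is heavy and $h(g)$ lies in the given interval is at most $\varepsilon$, up to a negligible relative error.

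Apply \eqref{eq:DV} with $F=1/\varepsilon$ on this event, $F=1$ if $g$ or $h$ is heavy, and $F=0$ otherwise. It gives $\II(g;h\mid S')\ge\log(1/\varepsilon)-\err$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
The first sentence follows from (R3) and (R4). Pool marks of the same kind and colour are exchangeable, and permuting them does not change the information in $\Omega_s$. So, by (R1) and Lemma~\ref{lem:cross}, any conditioning on at most $r$ marks of each kind and colour can be enlarged to $C_r$, at a cost of $\err$.

To bound $\beta$, condition on $g_{\rm red}$, subtract it using (R2), and enlarge to $C_{r+1}$. To bound $\Phi(s,r+1)$, add the four new marks one at a time, using \eqref{eq:chain} and (R4).
\end{proof}

The same rules give
\begin{equation}\label{eq:xy}
\beta(s,r)\le\beta(s,r+1)+\err,\qquad \delta(y\mid C_r,x,\Omega_s)\le\beta(s,r+1)+\err,
\end{equation}
where $C_r$ does not involve $x$ or $y$. For the second inequality, add the red part of $x$ by Lemma~\ref{lem:cross}, and change basis by (R2).

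\section{Proof of the reversibility inequality}

We prove Proposition~\ref{prop:rev}. Let $C$ be $C_{r+1}$, formed from columns and rows beyond the $(m+1)$st. Let $C'$ be formed from the same columns and rows in the state $s+c$. Put
\[
\Sigma=(C,x,y),\qquad \Sigma'=(C',e,e^\vee),\qquad S=(\Omega_s,E).
\]

\paragraph{The pivot does not increase the deficiency.}
Write $[\Sigma]$ for the isomorphism class. Because our identification of the group is uniformly random,
\[
\HH(\Sigma\mid S,Q)-\E\log\#\Aut G=\HH([\Sigma]\mid S,Q)-\E\log\#\Aut\Sigma .
\]
Given $E$, the classes $[\Sigma]$ and $[\Sigma']$ determine each other and have isomorphic automorphism groups. Let $k,l$ be the numbers of marks of $\Sigma$. By \eqref{eq:pivot}, the map between the positions has Jacobian $|q|^{-k-l}$. So the image of an $\varepsilon$-cube $Q$ meets $|q|^{-k-l}\omega^{-1-kl}$ cubes $Q'$ of side $\omega\varepsilon$, up to a negligible relative error. It follows that
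\[
\HH([\Sigma']\mid S,Q')\gtrsim\HH([\Sigma]\mid S,Q)+(k+l)\,\E\log|q|+(1+kl)\log\omega .
\]
Since $\#G_{m+1}=|q|\,\#G_m$, the extra terms cancel in the definition of $D$, and
\begin{equation}\label{eq:conserve}
D_{\omega\varepsilon}(\Sigma'\mid S)\lesssim D_\varepsilon(\Sigma\mid S).
\end{equation}

\paragraph{The right side.}
The entries $E$ are independent of $(\Sigma,\Omega_s)$. So \eqref{eq:chain}, (R4) and \eqref{eq:xy} give
\[
D(\Sigma\mid S)\le\Phi(s,r+1)+2\beta(s,r+2)+\err .
\]

\paragraph{The left side.}
By \eqref{eq:chain},
\[
D(\Sigma'\mid S)\ge D(C'\mid S)+\delta(e\mid C',S)+\delta(e^\vee\mid C',e,S).
\]
The first term is $\gtrsim\Phi(s+c,r+1)$, by (F2) and (R1).

Let $g$ be the part of colour $c$ of the last column of $C'$, and let $g^*$ be obtained by flipping its $(m+1)$st bit. Then $g^*=g\pm e$, with the sign known from $E$. By (R2), $\delta(e\mid C',S)\gtrsim\delta(g^*\mid C',S)$, the latter at the next finer scale.

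Remove the last column of $C'$ from the conditioning by (R1), and the last row by Lemma~\ref{lem:cross}. Flipping a bit does not change the law of $M$. By (F2), $S$ determines the cube $\Omega_{s+c}$ of the flipped matrix. Therefore
\[
\delta(e\mid C',S)\ge\alpha_c(s+c,r)-\err .
\]
The third term has the same lower bound. To see this, flip a bit of the last row instead, and also remove $e$ by Lemma~\ref{lem:cross}. Inserting these bounds in \eqref{eq:conserve} proves the proposition. \qed

\section{Proof of the sumset inequality}\label{sec:sumset}

We prove Proposition~\ref{prop:sum}. We build a combination of marks with large coefficients, whose deficiency is almost that of a single mark. We then show that this combination is uniform.

\subsection{Combinations of marks}

Put $J=22(a_*+1)+1$. Let $g_0,\dots,g_J$ be column marks outside $C_r$ with alternating colours, where $g_0$ has a prescribed colour $c$. Let $\Omega^+$ consist of $\Omega_s$ and, for each $j$, the cube of side $\omega^{j+1}\varepsilon_m$ containing the pairings of $g_j$ with the row marks of $C_r$. In this subsection, all entropies are conditional on $(C_r,\Omega^+)$. Deficiencies are taken at a sufficiently fine scale $\varepsilon$.

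A \emph{combination led by $i$} is a sum $w=g_i+\sum_{j>i}c_jg_j$, with integers $|c_j|\le n^{10}$. Its \emph{excess} is
\[
X(w)=\HH(w)-\HH\big(g_i\mid(g_j)_{j\ne i}\big)\ \ge0.
\]
Since the sides of the cubes decrease rapidly, the pairings of $\sum_{j>i}c_jg_j$ are known up to an error that is negligible relative to the cube of $g_i$. By Lemma~\ref{lem:flat}, both $\HH(Q_w)$ and $\HH(Q_{g_i}\mid(g_j)_{j\ne i})$ are therefore $\approx2r\log(\omega^{i+1}\varepsilon_m/\varepsilon)$. Given the conditioning, the class of $w$ in $G$ determines its pairings, since they are known both modulo $1$ and to within less than $1$. Hence
\begin{equation}\label{eq:excess}
X(w)\approx\delta\big(g_i\mid C_r,(g_j)_{j\ne i},\Omega_s\big)-\delta(w\mid C_r,\Omega^+).
\end{equation}
We could write $\Omega_s$ in the first term because the other marks and $Q_{g_i}$ determine the rest of $\Omega^+$.

If $g_i$ has colour $c'$, that first term lies between $\alpha_{c'}(s,r)$ and $\alpha_{c'}(s,r+J)+\err$. So, for $j>i$ of the opposite colour,
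\[
X(g_i)\le\alpha_{c'}(s,r+J)-\alpha_{c'}(s,r)+\err,\qquad X(g_i+g_j)\le\alpha_{c'}(s,r+J)-\beta(s,r)+\err .
\]
The right sides are non-negative, for both colours. All these excesses are thus at most
\[
\kappa=2\alpha(s,r+J)-\alpha(s,r)-2\beta(s,r)+\err .
\]

We use two inequalities. First, let $j,j'>i$ be distinct, with colour opposite to that of $i$. Submodularity gives
\[
\HH(g_i+g_j+g_{j'})+\HH(g_i,g_j,g_{j'})\le\HH(g_i+g_j,\,g_{j'})+\HH(g_i+g_{j'},\,g_j).
\]
The joint entropy of three marks is at least the sum of their entropies given all other marks. So $X(g_i+g_j+g_{j'})\le4\kappa$.

Second, let $w$ be led by $0$ and $u$ by $i>0$, and let $c_i$ be the coefficient of $g_i$ in $w$. Then $w'=w-c_iu$ does not involve $g_i$, so
\[
\HH(w)+\HH(u)\ge\HH(w',u)\ge\HH(w')+\HH\big(g_i\mid(g_j)_{j\ne i}\big).
\]
That is, $X(w')\le X(w)+X(u)$.

Suppose that the last term of $w$ is $b\,g_i$. At a cost of $O(\kappa)$ in the excess, we can make either of two moves.
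\begin{itemize}
\item \emph{Split}: replace it by $-b\,g_{i+1}-b\,g_{i+3}$, using $u=g_i+g_{i+1}+g_{i+3}$.
\item \emph{Double}: replace it by $2b\,g_{i+4}$, by splitting and then using $g_{i+1}+g_{i+4}$ and $g_{i+3}+g_{i+4}$.
\end{itemize}
Two successive splits leave behind one mark of each colour. Start from $g_0+g_1$, and perform $a_*+1$ rounds of six splits, doubling between rounds. We arrive at
\[
w=g_0+U_1+U_2+U_3\pm2^{a_*}g_j,\qquad X(w)=O(L\kappa),
\]
where the summands involve disjoint sets of marks, and each $U_i$ has the form
\[
\sum_{a=0}^{a_*}2^a\big(\pm\text{ a red mark }\pm\text{ a blue mark}\big).
\]
We will show that
\begin{equation}\label{eq:uniform}
\delta(w\mid C_r,\Omega^+)\le\err .
\end{equation}
By \eqref{eq:excess}, this gives $\alpha_c(s,r)\le O(L\kappa)+\err$ for both colours, which is Proposition~\ref{prop:sum}.

\subsection{Proof of \eqref{eq:uniform}}

By Lemma~\ref{lem:cross}, we may add all the row marks of the pool to $C_r$. By (R1), we may then condition on the following data, which determine $\Omega^+$:
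\begin{itemize}
\item $M_m$, the identification of $G_m$, and all marks other than those in $U_1,U_2,U_3$;
\item for each remaining mark $g$, the cube of side $\varepsilon^+=\omega^{J+1}\varepsilon_m$ containing $\pi(g)$.
\end{itemize}
The remaining marks are still independent. Put $K=1/(\omega\varepsilon^+)$. By Lemma~\ref{lem:flat}, we may use the cube containing $\pi(g)+\eta/K$ instead, with independent noises $\eta$ as in the proof of that lemma. Discarding a negligible event, we may also assume that each of these cubes had probability at least $\exp(-L^{O(1)})$.

Before conditioning on the cubes, $U_i$ is uniform on a box of side $2^{a_*+1}$ in $\Z^m$. The lattice $M_m\Z^m$ has a fundamental domain inside $[0,m]^m$. So $U_i$ takes each value in $G$ with probability at most $2/\#G$. After conditioning, Parseval's identity gives
\begin{equation}\label{eq:l2}
\sum_{\theta\in G^\vee}|\widehat U_i(\theta)|^2\le\exp(L^{O(1)}),\qquad\text{where }\widehat U_i(\theta)=\E\,e^{2\pi i\,\theta(U_i)}.
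\end{equation}

Let $\mathcal N$ be the set of integer combinations of row marks with coefficients bounded by $K$. Take $\theta\notin\mathcal N$, let $a$ be given by Lemma~\ref{lem:LO}(d), and let $g$ be the red mark with coefficient $\pm2^a$ in $U_3$. Conditioning on its cube weights the law of $g$ by a function of $\pi(g)$. The Fourier transform of this function is supported in $|\xi|\le K$ and bounded by $\exp(L^{O(1)})$. So \eqref{eq:cos} gives
\[
|\widehat U_3(\theta)|\le\exp\big(L^{O(1)}-n^{1/25}/5\big).
\]
Combining this with \eqref{eq:l2} for $U_1$ and $U_2$, we see that $\sum_{\theta\notin\mathcal N}|\widehat w(\theta)|$ is negligible.

Thus, up to a uniformly negligible error, the density of $w$ relative to the uniform measure on $G$ is a trigonometric polynomial in its pairings. The polynomial has Lipschitz constant at most $\exp(L^{O(1)})$, a bound that does not depend on $\varepsilon$. For a sufficiently fine scale $\varepsilon$, it varies negligibly on each $\varepsilon$-cube. The conditioning determines $Q_w$ from its reduction modulo $1$. By (R3), the deficiency is negligible. \qed

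\section{Proof of the mixing inequality}\label{sec:mix}

We prove Proposition~\ref{prop:mix}. Let $\lambda$, $\Lambda$ and $S$ be either of the two choices in (F1), for the step from $s_{t-1}$ to $s$. Then $D_\lambda(G_m\mid S)$ is one or the other of the two quantities to be bounded. Put $\Gamma=\sum_{j<t}\beta(s_j,1)+\err$.

\subsection{Comparison with a Markov chain}

Let $G^{(j)}$ be the cokernel in the state $s_j$. In the step from $s_j$ to $s_{j+1}$, the group $H$ of \S\ref{sec:pivot} has torsion subgroup $T_j=\ker(y:G^{(j)}\to\Q/\Z)$. Choose, as a function of $(G^{(j)},y)$, an isomorphism $H\cong\Z\oplus T_j$ under which $\phi(a,\tau)=a/\ord(y)$. Writing $v_2=(a_j,\tau_j)$, we have
\[
G^{(j+1)}\cong(\Z\oplus T_j)/(a_j,\tau_j).
\]
By (F2), $S$ is determined by $G^{(j)}$, $\Omega_{s_j}$, and entries of $M$ that are independent of the corner and the pool at $s_j$. So (R3), \eqref{eq:xy} and the convexity of relative entropy give two facts.
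\begin{itemize}
\item[(i)] Given $G^{(j)}$ and $S$, the character $y$ has relative entropy at most $\beta(s_j,1)+\err$ with respect to the uniform measure. For uniform $y$, the group $T_j$ would have the law of the quotient of $G^{(j)}$ by a uniform element.
\item[(ii)] The $\varepsilon$-interval containing $q$ confines $a_j$ to an interval $I_j$ of at least $\Xi^{1/2}$ non-zero integers, bounded by $n^n$. Given $(G^{(j)},y,I_j,S)$, and hence also given $(T_j,I_j,S)$, the pair $(a_j,\tau_j)$ has relative entropy at most $\beta(s_j,1)+\err$ with respect to the uniform measure on $I_j\times T_j$.
\end{itemize}

For each value of $S$, consider two Markov chains
\[
T_0\to I_0\to(a_0,\tau_0)\to G^{(1)}\to T_1\to\cdots\to T_{t-1},
\]
in which $T_j$ is remembered until $G^{(j+1)}$ has been formed. The chain $P$ uses the true initial law and the true conditional law at each arrow, so each $T_j$ has its true law. The chain $P'$ uses the uniform choices in (i) and (ii) instead. It draws $I_j$ as $P$ does, and takes any interval as in (ii) when that law is undefined. The relative entropy of $P$ with respect to $P'$ is at most $2\Gamma$.

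\subsection{The model chain}

A uniform element of $(\Z\oplus T)/(a,\tau)$ is represented by $(a',\tau')$, with $a'$ uniform in $\{1,\dots,|a|\}$ and $\tau'$ uniform in $T$. Apply Euclid's algorithm to $a$ and $a'$. A step of $P'$ then takes the form
\begin{equation}\label{eq:step}
T\longmapsto T'=(\Z\oplus T)\big/\big\langle(k,\sigma),(0,\sigma')\big\rangle,\qquad \#T'=\frac{k\,\#T}{\ord(\sigma')},
\end{equation}
where $k=\gcd(a,a')$, and $\sigma,\sigma'$ are uniform in $T$ and independent of each other and of $k$.

\paragraph{Convergence.}
For $b\le n^n$ we have $\PP(b\mid k)=b^{-2}+O(b^{-1}\Xi^{-1/2})$. By M\"obius inversion, the law of $k$ is negligibly far from $1/(\zeta(2)k^2)$. With that exact law, \eqref{eq:step} is the operator $\Delta$ that takes the quotient of $\widehat\Z\oplus T$ by two Haar random elements. We claim that $\Delta^{t-1}$ sends any $T$ of rank at most $\rho$ to a law negligibly far from $\mu_1$.

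Present $T$ by a $\rho\times\rho$ matrix and append a zero row, so that the cokernel over $\widehat\Z$ is $\widehat\Z\oplus T$. A step of $\Delta$ appends two Haar columns and transposes. After $t-1$ steps, we reach the cokernel of a $(\rho+t-1)\times(\rho+t)$ matrix whose entries outside one $\rho\times(\rho+1)$ corner are Haar. Its first $\rho$ rows define a surjection if $t-1$ uniform elements generate $T$. This fails with probability at most $\sum_pp^{\rho-t+1}$, which is negligible. When it holds, the cokernel has the law of that of a Haar $(t-1)\times t$ matrix, whatever $T$ was.

The cokernels of Haar $j\times(j+1)$ matrices also evolve by $\Delta$, and converge in law to $\mu_1$ \cite{Wo,NW}. So $\mu_1$ is stationary. It gives negligible mass to ranks above $\rho$, and the claim follows.

\paragraph{An exponential moment.}
Let $\mathcal R$ be the event that all $T_j$ have rank at most $\rho$. By Lemma~\ref{lem:LO}(a), its complement has negligible probability under $P$. Under $P'$, put
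\[
\ell_j=\log k+\log\big(\ex T_j/\ord(\sigma')\big)
\]
for the $j$th step. On $\mathcal R$, \eqref{eq:step} gives $\log\#T_{j+1}\le(1-1/\rho)\log\#T_j+\ell_j$. Since $\#T_0\le n^n$, we get
\[
\log\#T_{t-1}\le1+\sum_j\ell_j .
\]

A divisor $b$ of $a$ divides $k$ with probability $1/b$. A divisor $b$ of $\ex T_j$ divides $\ex T_j/\ord(\sigma')$ with probability at most $1/b$. Each of $a$ and $\ex T_j$ has at most $n^2$ prime factors. So, given the past,
\[
\E_{P'}\,e^{\ell_j/L}\le\prod_{p\le n^3}\big(1-p^{1/L-1}\big)^{-2}=L^{O(1)}\le n .
\]
Let $f$ be the density of the true law of $T_{t-1}$, given $S$, with respect to $\mu_1$. On $\mathcal R$ we have $f\le1/\mu_1(T_{t-1})\le c_0(\#T_{t-1})^{\rho+1}$. Therefore
\begin{equation}\label{eq:moment}
\E_{P'}\big[1_{\mathcal R}\,f^{1/((\rho+1)L)}\big]\le\exp(3L^5).
\end{equation}

\subsection{Conclusion}

Put $\gamma=L^{-9}$. By \eqref{eq:moment}, the event $f^\gamma>e$ contributes at most $\exp(3L^5-cL^6)$ to $\E_{P'}[1_{\mathcal R}f^\gamma]$. By the convergence of the model chain, the rest is $\lesssim\E_{\mu_1}f^\gamma\le1$. Apply \eqref{eq:DV} with $F=f^\gamma$ on $\mathcal R$ and $F=e^{-n}$ elsewhere. We obtain
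\[
\E_P\log f\lesssim2L^9\,\Gamma .
\]
This bounds the relative entropy of $T=T_{t-1}$, given $S$, with respect to $\mu_1$.

Finally, consider the last step. By (F1), the interval $I_{t-1}$ is almost uniformly placed among the integers $a$ of the given sign with $\log(|a|\,\#T)\in\Lambda$. Change the sign of $v_2$, if necessary, to make $a$ positive. By (ii), given $T$ and $S$, the pair $(a,\tau)$ then has relative entropy at most $\Gamma$ with respect to the uniform measure on all allowed pairs.

Compare this with the probability measure on allowed triples $(T,a,\tau)$ that is proportional to $1/(\#T\,\#\Aut T)$. Outside a negligible event, the $T$ that occurs admits at least $\Xi^{1/2}$ values of $a$. For such $T$, the marginal of this measure is $\mu_1(T)$, up to a negligible relative error. So the triple has relative entropy $O(L^9\Gamma)$ with respect to it.

By \eqref{eq:ext}, the image of this measure under $(T,a,\tau)\mapsto(\Z\oplus T)/(a,\tau)$ is proportional to $\#G/\#\Aut G$. On $\Lambda$, the factor $\#G$ is constant up to a negligible relative error. Relative entropy does not increase under a map, so \eqref{eq:mass} gives $D_\lambda(G_m\mid S)\le O(L^9\Gamma)$. This proves Proposition~\ref{prop:mix} and completes the proof of Theorem~\ref{thm:main}. \qed

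\end{document}
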